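\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assump}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\defined}{\triangleq}
\newcommand{\partialC}{\partial_{\rm C}}
\newcommand{\LnF}{L_{\nabla\!F}}
\newcommand{\trans}{\mathsf{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\minimize}{minimize}

\title{Manifold Sampling with Optimal Evaluation Complexity\\ for Lipschitz Compositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

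\begin{document}
\maketitle

\begin{abstract}
We determine the number of evaluations of a smooth black-box map $F\colon\R^n\to\R^p$ needed to find an approximately stationary point of $f=h\circ F$, where $h$ is a known Lipschitz function that need not be convex or piecewise smooth. We give a randomized manifold sampling algorithm whose cluster points are almost surely Clarke stationary. It reaches a Goldstein $\eps$-stationary point with $O(n\eps^{-2})$ evaluations of $F$ and polynomial additional work, regardless of the number of manifolds. A deterministic variant with harder subproblems satisfies the same evaluation bound for a stronger notion of stationarity. We then prove that every randomized algorithm needs $\Omega(n\eps^{-2})$ evaluations in every dimension $n\ge10$, even if $h$ is the identity. Earlier lower bounds of this order required the dimension to grow at least like $\eps^{-2}$. The same construction shows that gradient descent is optimal for unconstrained smooth nonconvex minimization in every fixed dimension $n\ge 10$.
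\end{abstract}

\section{Introduction}
The subject of this paper is the problem
\begin{equation}\label{eq:problem}
\minimize_{x\in\R^n}\; f(x)\defined h(F(x)).
\end{equation}
The outer function $h\colon\R^p\to\R$ is known and cheap, but it may be nonsmooth and nonconvex. The inner map $F\colon\R^n\to\R^p$ is smooth and expensive, and only its values can be observed. The cost of a method is therefore its number of evaluations of $F$.

Larson, Menickelly, and Zhou~\cite{LMZ} study \eqref{eq:problem} when $h$ is a \emph{continuous selection}, that is, a continuous function that agrees at each point with one of finitely many smooth functions $h_j$. Their \emph{manifold sampling} algorithm builds search directions from \emph{generators}, which are products of a model Jacobian with gradients of the $h_j$ active nearby. Their main result \cite[Theorem~5.1]{LMZ} asserts that cluster points of the iterates are Clarke stationary. It gives no rate. They leave worst-case complexity open and point out the obstacle: one iteration may have to discover every $h_j$, paying an evaluation of $F$ for each.

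We remove the selection hypothesis and obtain the optimal rate. Let $L$ be the product of the Lipschitz constants of $h$ and $\nabla F$, let $G$ be the product of those of $h$ and $F$, let $D$ bound $f(x^0)-\inf f$, and put
\[
T\defined LD/\eps^2 .
\]
\begin{enumerate}[leftmargin=20pt]
\item For every Lipschitz $h$, the cluster points of Algorithm~\ref{alg:ms} are almost surely Clarke stationary. With high probability the algorithm finds an $(\eps/L,\eps)$-Goldstein stationary point using $O(n+nT+\sqrt n\,G/\eps)$ evaluations and polynomial additional work (Theorem~\ref{thm:main}).
\item If subproblems involving only $h$ are solved globally, then $O(n+nT+n\log\log(3+\eps/(L\delta)))$ evaluations suffice to come within any distance $\delta$ of a point where $f$ has no descent of slope greater than $\eps$. This method is deterministic (Theorem~\ref{thm:det}).
\item For every $n\ge10$ and every $T$ above an absolute constant, all randomized algorithms need $\Omega(nT)$ evaluations (Theorem~\ref{thm:lower}). The evaluation complexity of \eqref{eq:problem} is thus $\Theta(nT)$ (Corollary~\ref{cor:minimax}).
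\end{enumerate}

\subsection{Literature review}
Manifold sampling was introduced for the $\ell_1$ norm in~\cite{LMW} and extended to piecewise-affine $h$ in~\cite{KLW}. A primal version, together with a method that minimizes $h$ composed with a model of $F$, appears in~\cite{LM}. The guarantees in these works are asymptotic. Derivative-free complexity bounds for \emph{convex} $h$ are proved in~\cite{GJV,GYY}, and Davar and Grapiglia~\cite{DG} obtain $O(n\eps^{-2})$ for $\ell_1$ and minimax problems.

For \emph{nonconvex} $h$, the closest result that we know is due to Drusvyatskiy, Ioffe, and Lewis~\cite{DIL}. Using Ekeland's principle~\cite{Ekeland}, they show that a short step to a global minimizer of a Taylor-like model certifies a nearly stationary point at a comparable distance. The outer loop of our deterministic method is a finite-difference version of that scheme, and we do not claim it as new. What we add there is a refinement that reduces the distance to any $\delta$ at doubly logarithmic cost.

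One can also treat $f$ as a Lipschitz black box and seek a $(\delta,\eps)$-stationary point in the sense of Goldstein~\cite{Goldstein,ZLJSJ}. Lin, Zheng, and Jordan~\cite{LZJ} connected this notion with averaging over balls, and we use their observation. The zeroth-order bound $O(nG^2D/(\delta\eps^3))$ of Kornowski and Shamir~\cite{KS24} is of order $n\eps^{-4}$ at $\delta=\eps/L$, where ours is of order $n\eps^{-2}$. Our reuse of one Jacobian for $n$ consecutive models is in the spirit of lazy Hessian updates~\cite{DCJ}.

Lower bounds are known for \emph{smooth} $f$. Carmon, Duchi, Hinder, and Sidford~\cite{CDHS} prove that $\Omega(T)$ value and gradient queries are needed when $n$ is at least of order $T$, or larger for randomized methods. Xia and Yuan~\cite{XY} recently proved that $\Omega(nT)$ values are needed when $n$ is at least of order $T\log T$. In low dimension the problem is easier: $O(\log T)$ queries suffice for $n=1$~\cite{CBS}, and Hollender and Zampetakis~\cite{HZ} show that the deterministic complexity is $\Theta(\sqrt T)$ for $n=2$. On a cube, gradient descent can be beaten in every fixed dimension~\cite{Vavasis,BM}. The complexity in fixed dimension $n\ge3$ is posed as an open problem in~\cite{HZ}, and \cite{XY} asks whether linear dependence on $D$ becomes optimal above some dimension threshold. Theorem~\ref{thm:lower} settles the unconstrained problem for all $n\ge10$.

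Several ingredients of that proof have precedents. A hidden path in a background that slopes back to its start is used in~\cite{HZ}, and a clock coordinate is used in lower bounds for local search~\cite{Zhang}. The factor $n$ comes from a well moving in a hidden direction, as in~\cite{XY}, where recursive constructions also appear. The new ingredient is a nesting of chambers that reuses the same coordinates at every scale and loses only a bounded factor in total.

\subsection{A motivating example}\label{sec:example}
Clarke stationarity of $f$ cannot be read off from the generators at one point. Take
\[
h(z)=|z_1|-|z_2|+z_3,\qquad F(x)=(x,\,x,\,x+x^2),\qquad x^0=0,
\]
so that $f(x)=x+x^2$. The assumptions of~\cite{LMZ} hold, and all four affine pieces of $h$ are essentially active at $F(0)$. With exact models the generators are $3$, $1$, and $-1$. Their convex hull contains $0$, so the algorithm of~\cite{LMZ} never moves, although $f'(0)=1$.

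The proof in~\cite{LMZ} thus establishes $0\in\nabla F(x^*)\,\partialC h(F(x^*))$. This condition is Clarke stationarity when the chain rule holds with equality, for instance when $h$ is Clarke regular~\cite{Clarke}, but it is weaker in general. All of our guarantees concern the subdifferential of $f$ itself.

\subsection{Notation and definitions}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_{\rm F}$ for the Frobenius norm, and $\cB(x;r)$ for a closed ball. As in~\cite{LMZ}, $\nabla F(x)\in\R^{n\times p}$ has columns $\nabla F_i(x)$. The Clarke subdifferential is $\partialC f(x)$. The Goldstein subdifferential $\partial_\delta f(x)$ is the convex hull of $\bigcup_{y\in\cB(x;\delta)}\partialC f(y)$. It is compact, and $\bigcap_{\delta>0}\partial_\delta f(x)=\partialC f(x)$. For a Lipschitz function $\psi$ on $\R^n$, we set $\psi_\delta(y)\defined\E\,\psi(y+\delta u)$ with $u$ uniform in the unit ball.

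\subsection{Organization}
Section~\ref{sec:setting} fixes the assumptions and the notions of stationarity. The algorithms are described in Section~\ref{sec:alg}. Section~\ref{sec:prelim} proves the estimates that Section~\ref{sec:analysis} turns into convergence and complexity theorems. Section~\ref{sec:lower}, which can be read on its own, proves the lower bound. Section~\ref{sec:discussion} lists what remains open.

\section{Problem Setting}\label{sec:setting}

\begin{assump}\label{ass:main}
There are positive constants $L_h$, $L_F$, $\LnF$, and $D$ with the following properties.
\begin{enumerate}[label=\textnormal{\textbf{\Alph*.}},leftmargin=20pt]
\item The function $h$ is Lipschitz on $\R^p$ with constant $L_h$.
\item For all $x,y\in\R^n$, we have $\|\nabla F(x)\|\le L_F$ and $\|\nabla F(x)-\nabla F(y)\|_{\rm F}\le\LnF\|x-y\|$.
\item The starting point satisfies $f(x^0)-\inf f\le D$.
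\end{enumerate}
We set $L\defined L_h\LnF$ and $G\defined L_hL_F$.
\end{assump}

The constants called $L_F$ and $\LnF$ in~\cite{LMZ} are bounds of exactly this kind. Remark~\ref{rem:local} treats the case where they hold only near a level set. Our algorithms take $L_h$, $L_F$, and $\LnF$ as inputs; the theorem in~\cite{LMZ} likewise restricts an algorithmic parameter in terms of such constants. We assume that $h$ can be evaluated, and that $\nabla h$ can be evaluated almost everywhere. For a continuous selection this asks only for the gradient of an active $h_j$, because two Lipschitz functions have equal gradients almost everywhere on the set where they agree.

\begin{definition}\label{def:stat}
A point $x$ is \emph{$(\delta,\eps)$-Goldstein stationary} if $\dist(0,\partial_\delta f(x))\le\eps$. It is \emph{$(\delta,\eps)$-Ekeland stationary} if some $\hat x\in\cB(x;\delta)$ is a local minimizer of $f+\eps\|\cdot-\hat x\|$.
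\end{definition}

The second property gives $\dist(0,\partialC f(\hat x))\le\eps$, so it implies the first.

\section{Manifold Sampling for Lipschitz Compositions}\label{sec:alg}

\subsection{Linear models}
Let $J(x,\Delta)\in\R^{n\times p}$ be the forward-difference Jacobian with step $\Delta/\sqrt n$. Its $i$th row is
\[
\frac{\sqrt n}{\Delta}\Big(F\big(x+\tfrac{\Delta}{\sqrt n}e_i\big)-F(x)\Big)^\trans .
\]
It costs $n$ evaluations once $F(x)$ is known. Our models of $F$ have the form $F(a)+J^\trans(\cdot-a)$. We call $a$ the \emph{anchor}. The matrix $J$ may have been computed at an earlier anchor.

\subsection{Sample set and generators}
At a point $y$ we sample the manifolds of $h$ along the \emph{model}, which costs no evaluations of $F$. The sample points are independent copies of
\begin{equation}\label{eq:sample}
z=F(a)+J^\trans(y-a+\delta u)+\nu v,
\end{equation}
where $u$ and $v$ are independent and uniform in the unit balls of $\R^n$ and $\R^p$. Since $z$ has a density, $h$ is almost surely differentiable at $z$, and we obtain a generator $J\nabla h(z)$. The search direction is the \emph{average} of the generators, in place of the minimum-norm element of their convex hull. An average approximates a gradient of the smoothed objective $f_\delta$ without any use of the chain rule for $f$. This avoids the difficulty of Section~\ref{sec:example}.

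\subsection{Refreshing the model}
For a given radius $\Delta$ we take $\delta=\Delta/\sqrt n$. The anchor is renewed, at the cost of one evaluation, each time the iterate has traveled a distance $\Delta/n$. The Jacobian is renewed, at the cost of $n$ evaluations, each time it has traveled a distance $\Delta$. Hence a path of length $\Delta$ costs $2n$ evaluations, however many short steps it contains.

\subsection{Algorithm statement}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Manifold sampling with averaged generators}\label{alg:ms}
Choose $x^0$, $\Delta_0>0$, and $\alpha\in(0,1)$; set $t\gets0$\;
\For{$k=0,1,2,\dots$}{
Set $\Delta_k\gets2^{-k}\Delta_0$, $\delta_k\gets\Delta_k/\sqrt n$, $\nu_k\gets\LnF\Delta_k^2/n$, $N_k\gets\lceil G/(L\Delta_k)\rceil$, and $y\gets x^k$\;
\For{$i=0,1,2,\dots$}{
\lIf{$N_k$ divides $i$}{set $a\gets y$ and evaluate $F(a)$}
\lIf{$nN_k$ divides $i$}{set $J\gets J(a,\Delta_k)$}
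Set $t\gets t+1$ and draw $\lceil8(N_k+1)^2\log(4t^2/\alpha)\rceil$ points $z$ from \eqref{eq:sample} with $\delta=\delta_k$, $\nu=\nu_k$\;
Let $g$ be the average of the generators $J\nabla h(z)$\;
\lIf{$\|g\|\le9L\Delta_k$}{set $x^{k+1}\gets y$ and leave the inner loop}
Set $y\gets y-\frac{\Delta_k}{nN_k}\,\frac{g}{\|g\|}$\;
}}
\end{algorithm}

The method is stated as Algorithm~\ref{alg:ms}. An execution of its inner loop body is a \emph{pass}, and $t$ counts passes. A pass in iteration $k$ is \emph{accurate} if $\|g-\nabla f_{\delta_k}(y)\|\le7L\Delta_k$.

\subsection{A deterministic variant}
Algorithm~\ref{alg:det} replaces sampling by approximate global minimization of a regularized model. The minimizers lie in $\cB(0;L_h\|J\|/L)$, so a finite grid search over values of $h$ solves the subproblem. This may take exponential time, but it requires no evaluations of $F$.

\begin{algorithm}[ht]
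\DontPrintSemicolon
\caption{Deterministic variant}\label{alg:det}
Choose $x^0$ and $\Delta_0>0$; evaluate $F(x^0)$\;
\For{$k=0,1,2,\dots$}{
Set $\Delta_k\gets2^{-k}\Delta_0$ and $y\gets x^k$\;
\While{true}{
Set $J\gets J(y,\Delta_k)$\;
Find $s$ that minimizes $h(F(y)+J^\trans s)+L\|s\|^2$ to within $L\Delta_k^2/2$; evaluate $F(y+s)$\;
\lIf{$f(y+s)>f(y)-L\Delta_k^2/2$}{set $x^{k+1}\gets y$ and leave the inner loop}
Set $y\gets y+s$\;
}}
\end{algorithm}

\section{Preliminary Analysis}\label{sec:prelim}
Assumption~\ref{ass:main} is in force in this section and the next. We begin with the error of the models.

\begin{lemma}\label{lem:model}
The matrix $J=J(x,\Delta)$ satisfies $\|J-\nabla F(x)\|_{\rm F}\le\LnF\Delta/2$, and for all $s$,
\begin{equation}\label{eq:modelerr}
|f(x+s)-h(F(x)+J^\trans s)|\le\tfrac L2\big(\Delta\|s\|+\|s\|^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Taylor's theorem gives
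\begin{equation}\label{eq:taylor}
\|F(x+s)-F(x)-\nabla F(x)^\trans s\|\le\tfrac12\LnF\|s\|^2 .
\end{equation}
So each of the $n$ rows of $J-\nabla F(x)$ has norm at most $\LnF\Delta/(2\sqrt n)$, which is the first claim. Combining it with \eqref{eq:taylor} and the Lipschitz continuity of $h$ gives \eqref{eq:modelerr}.
\end{proof}

The next lemma collects standard facts on smoothing; see \cite{FKM,LZJ}. Here $\omega$ is uniform on the unit sphere of $\R^n$.

\begin{lemma}\label{lem:smooth}
If $\psi$ is Lipschitz on $\R^n$, then $\psi_\delta$ is continuously differentiable and
\begin{equation}\label{eq:rms}
\|\nabla\psi_\delta(y)\|\le\frac{\sqrt n}{\delta}\big(\E\,\psi(y+\delta\omega)^2\big)^{1/2}.
\end{equation}
Moreover, $\nabla f_\delta(y)\in\partial_\delta f(y)$, the gradient $\nabla f_\delta$ is Lipschitz with constant $G\sqrt n/\delta$, and $|f_\delta-f_{\delta'}|\le G|\delta-\delta'|$ for $\delta,\delta'\ge0$, where $f_0=f$.
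\end{lemma}
\begin{proof}
By the divergence theorem, $\nabla\psi_\delta(y)=\E\nabla\psi(y+\delta u)=(n/\delta)\,\E[\psi(y+\delta\omega)\omega]$. For a unit vector $b$ we have $\E(b^\trans\omega)^2=1/n$, so the Cauchy--Schwarz inequality gives \eqref{eq:rms}. The formula $\nabla f_\delta(y)=\E\nabla f(y+\delta u)$ is an average of elements of the compact convex set $\partial_\delta f(y)$. The last two claims hold because $f$ is $G$-Lipschitz; for the first of them, apply \eqref{eq:rms} to $\psi=f-f(\cdot+y'-y)$.
\end{proof}

Because \eqref{eq:rms} involves a root mean square, the factor $\sqrt n$ cancels against the error of a stale Jacobian. This is the reason that the refresh schedule works.

\begin{lemma}\label{lem:accurate}
Conditionally on the past, pass $t$ of Algorithm~\ref{alg:ms} is accurate with probability at least $1-\alpha/(2t^2)$.
\end{lemma}
\begin{proof}
We drop the index $k$. The schedule ensures that $\|y-a\|\le\Delta/n$ and that $J$ was computed within distance $\Delta$ of $a$. By Lemma~\ref{lem:model}, the matrix $E\defined J-\nabla F(a)$ satisfies $\|E\|_{\rm F}\le\frac32\LnF\Delta$. Let
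\[
m(x)\defined\E_v\,h\big(F(a)+J^\trans(x-a)+\nu v\big).
\]
The convolution of $h$ with the density of $\nu v$ is continuously differentiable, and its gradient is the convolution of $\nabla h$ with that density. Hence each generator has mean $\E\nabla m(y+\delta u)=\nabla m_\delta(y)$.

Put $\psi=f-m$. Since $\|y-a+\delta\omega\|\le2\delta$, \eqref{eq:taylor} gives
\[
|\psi(y+\delta\omega)|\le L_h\big(\|E^\trans(y-a)\|+\delta\|E^\trans\omega\|+2\LnF\delta^2+\nu\big).
\]
Now $\E\|E^\trans\omega\|^2=\|E\|_{\rm F}^2/n$. The root mean square of the right-hand side is therefore at most $(\frac32+\frac32+2+1)L\Delta^2/n$. As $\sqrt n/\delta=n/\Delta$, \eqref{eq:rms} yields
\[
\|\nabla f_\delta(y)-\nabla m_\delta(y)\|\le6L\Delta .
\]

It remains to bound the sampling error. Each generator has norm at most $L_h\|J\|\le G+L\Delta\le(N+1)L\Delta$. Pinelis's inequality \cite[Theorem~3.5]{Pinelis} states that the average of $B$ independent centered vectors in a Hilbert space, each of norm at most $b$, has norm at least $r$ with probability at most $2\exp(-Br^2/(2b^2))$. With $b=2(N+1)L\Delta$ and $r=L\Delta$, this probability is at most $\alpha/(2t^2)$.
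\end{proof}

The last lemma of this section is a quadratically convergent form of Ekeland's principle for compositions.

\begin{lemma}\label{lem:refine}
Suppose that $f(x')\ge f(x)-4L\Delta^2$ for all $x'\in\cB(x;\Delta)$. Set
\[
r_i=2^{-i}3^{-2^i}\Delta,\qquad a_i=24L\Delta(1-2^{-i}),\qquad y^0=x,
\]
and let $y^{i+1}=y^i+s^i$, where $s^i$ minimizes $h(F(y^i)+J(y^i,r_i)^\trans s)+a_{i+1}\|s\|$ over $\cB(0;r_i)$ to within $Lr_i^2$. Then $y^i$ is $(2\Delta3^{-2^i},24L\Delta)$-Ekeland stationary for every $i$.
\end{lemma}
\begin{proof}
We show by induction that
\begin{equation}\label{eq:ekeland}
f(x')\ge f(y^i)-a_i\|x'-y^i\|-(a_{i+1}-a_i)r_i\qquad\text{for all }x'\in\cB(x;\Delta).
\end{equation}
For $i=0$ this is the hypothesis. Assume \eqref{eq:ekeland}, and let $\phi=f+a_{i+1}\|\cdot-y^i\|$. By \eqref{eq:modelerr} the model error on $\cB(y^i;r_i)$ is at most $Lr_i^2$, so
\[
\phi(y^{i+1})\le\phi(x')+3Lr_i^2
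\]
for all $x'$ in that ball. If $x'\in\cB(x;\Delta)$ lies outside that ball, then \eqref{eq:ekeland} gives $\phi(x')\ge\phi(y^i)$, and the same inequality follows. By the triangle inequality,
\[
f(x')\ge f(y^{i+1})-a_{i+1}\|x'-y^{i+1}\|-3Lr_i^2\qquad\text{for all }x'\in\cB(x;\Delta).
\]
Since $3Lr_i^2=(a_{i+2}-a_{i+1})r_{i+1}$, the induction is complete.

The points $y^i$ converge to some $\hat x$ with $\|y^i-\hat x\|\le\sum_{l\ge i}r_l\le2\Delta3^{-2^i}$. In particular, $\hat x$ is interior to $\cB(x;\Delta)$. Letting $i\to\infty$ in \eqref{eq:ekeland} shows that $\hat x$ minimizes $f+24L\Delta\|\cdot-\hat x\|$ on this ball.
\end{proof}

\section{Analysis of Manifold Sampling}\label{sec:analysis}
The argument has three parts.
\begin{description}[leftmargin=0.2in]
\item[Lemma~\ref{lem:descent}] shows that an accurate pass either certifies approximate stationarity or decreases $f_{\delta_k}$ in proportion to the distance traveled.
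\item[Theorem~\ref{thm:main}] deduces convergence and complexity for Algorithm~\ref{alg:ms}.
\item[Theorem~\ref{thm:det}] does the same for Algorithm~\ref{alg:det} followed by Lemma~\ref{lem:refine}.
\end{description}

\begin{lemma}\label{lem:descent}
Consider an accurate pass in iteration $k$ of Algorithm~\ref{alg:ms}. If it ends the iteration, then $x^{k+1}$ is $(\delta_k,16L\Delta_k)$-Goldstein stationary. Otherwise
\[
f_{\delta_k}(y-\ell g/\|g\|)\le f_{\delta_k}(y)-\ell L\Delta_k\qquad\text{for }0\le\ell\le\Delta_k/(nN_k).
\]
\end{lemma}
\begin{proof}
In the first case $\|\nabla f_{\delta_k}(y)\|\le(9+7)L\Delta_k$, and Lemma~\ref{lem:smooth} applies. In the second case $\nabla f_{\delta_k}(y)^\trans g/\|g\|\ge\|g\|-7L\Delta_k\ge2L\Delta_k$. By Lemma~\ref{lem:smooth}, the gradient changes along the step by at most $(Gn/\Delta_k)\ell\le G/N_k\le L\Delta_k$.
\end{proof}

\begin{theorem}\label{thm:main}
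Let Assumption~\ref{ass:main} hold, and let $\{x^k\}$ be generated by Algorithm~\ref{alg:ms}.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=24pt]
\item Almost surely, every iteration terminates and every cluster point $x^*$ of $\{x^k\}$ satisfies $0\in\partialC f(x^*)$.
\item With probability at least $1-\alpha$, the following holds for all $K\ge0$. The point $x^{K+1}$ is $(\delta_K,16L\Delta_K)$-Goldstein stationary, and the number of evaluations of $F$ used to compute it is at most
\[
(K+1)(n+1)+\frac{2n(D+2G\delta_0)}{L\Delta_K^2}.
\]
\end{enumerate}
In particular, if $\Delta_0=\eps/(16L)$, then with probability at least $1-\alpha$ the point $x^1$ is $(\eps/(16L\sqrt n),\eps)$-Goldstein stationary and costs at most
\[
n+1+512\,nT+64\sqrt n\,G/\eps
\]
evaluations of $F$. On the same event, the number of gradients of $h$ used is polynomial in $n$, $T$, $G/\eps$, and $\log(1/\alpha)$.
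\end{theorem}
\begin{proof}
By Lemma~\ref{lem:accurate} and the Borel--Cantelli lemma, almost surely only finitely many passes are inaccurate. Each accurate pass that does not end iteration $k$ lowers $f_{\delta_k}\ge\inf f$ by a fixed amount, so every iteration terminates. For all large $k$, Lemma~\ref{lem:descent} shows that $x^{k+1}$ is $(\delta_k,16L\Delta_k)$-Goldstein stationary. Let $x^*$ be a cluster point and let $\delta>0$. Then $\partial_{\delta_k}f(x^{k+1})\subseteq\partial_\delta f(x^*)$ for infinitely many $k$, and hence $0\in\partial_\delta f(x^*)$. As $\delta$ is arbitrary, (i) follows.

Since $\sum_t\alpha/(2t^2)\le\alpha$, all passes are accurate with probability at least $1-\alpha$. Assume that they are. Suppose that iteration $k$ takes $I_k$ steps, and put $D_k=f_{\delta_k}(x^k)-f_{\delta_k}(x^{k+1})$. Lemma~\ref{lem:descent} gives $I_k/N_k\le nD_k/(L\Delta_k^2)$. The number of evaluations in iteration $k$ is therefore at most
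\[
\Big(1+\frac{I_k}{N_k}\Big)+n\Big(1+\frac{I_k}{nN_k}\Big)\le n+1+\frac{2nD_k}{L\Delta_k^2}.
\]
Each $D_k$ is nonnegative. By the last claim of Lemma~\ref{lem:smooth},
\[
\sum_{k\le K}D_k\le f_{\delta_0}(x^0)-\inf f+G\sum_{k<K}(\delta_k-\delta_{k+1})\le D+2G\delta_0 .
\]
This proves (ii). For the final claims take $K=0$. Then $N_0=\lceil16G/\eps\rceil$, there are at most $1+N_0(256\,nT+32\sqrt n\,G/\eps)$ passes, and pass $t$ uses $O(N_0^2\log(4t/\alpha))$ gradients of $h$.
\end{proof}

\begin{remark}[local constants]\label{rem:local}
Suppose, as in~\cite{LMZ}, that the level set $\{f\le f(x^0)\}$ is bounded and that the bounds on $F$ hold only within a distance $\Delta_{\max}$ of it. Let $h$ be merely locally Lipschitz. On the compact set of points at distance exactly $\Delta_{\max}/2$ from the level set, $f\ge f(x^0)+c$ for some $c>0$. While the passes are accurate, the proof above gives $f\le f(x^0)+3G\delta_0$ along the polygonal path of the algorithm. If $\Delta_0$ is small enough, the path therefore never reaches that set, and $h$ is used only on a bounded set. The conclusions of both (i) and (ii) then hold with probability at least $1-\alpha$.
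\end{remark}

\begin{theorem}\label{thm:det}
Let Assumption~\ref{ass:main} hold. Every cluster point $x^*$ of the sequence $\{x^k\}$ generated by Algorithm~\ref{alg:det} satisfies
\[
f(x^*+s)\ge f(x^*)-2L\|s\|^2\qquad\text{for all }s\in\R^n.
\]
In particular, $0\in\partialC f(x^*)$ and $f$ has no direction of first-order descent at $x^*$. For any $\delta,\eps>0$, one iteration with $\Delta_0=\eps/(24L)$, followed by the refinement of Lemma~\ref{lem:refine}, yields a $(\delta,\eps)$-Ekeland stationary point using at most
\[
1+(n+1)\Big(2+1152\,T+\log_2\log_3\big(3+\tfrac{\eps}{12L\delta}\big)\Big)
\]
evaluations of $F$.
\end{theorem}
\begin{proof}
Each execution of the inner loop costs $n+1$ evaluations. Each accepted step lowers $f$ by at least $L\Delta_k^2/2$, so iteration $k$ has at most $1+2D/(L\Delta_k^2)$ executions. Consider the last one, in which $y=x^{k+1}$, and let $m(s)=h(F(y)+J^\trans s)$. By \eqref{eq:modelerr}, $|f(y+s)-m(s)|\le L\|s\|^2+L\Delta_k^2/8$. For the rejected step $s$ and any $s'$, it follows that
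\begin{align*}
f(y)-\tfrac12L\Delta_k^2<f(y+s)&\le m(s)+L\|s\|^2+\tfrac18L\Delta_k^2\\
&\le m(s')+L\|s'\|^2+\tfrac58L\Delta_k^2\le f(y+s')+2L\|s'\|^2+\tfrac34L\Delta_k^2 .
\end{align*}
Thus $f(x^{k+1}+s')\ge f(x^{k+1})-2L\|s'\|^2-2L\Delta_k^2$. Passing to the limit along a subsequence proves the first claim. For $k=0$, the same inequality is the hypothesis of Lemma~\ref{lem:refine} with $x=x^1$ and $\Delta=\Delta_0$. It suffices to perform $\lceil\log_2\log_3(3+2\Delta_0/\delta)\rceil$ refinement steps, and each costs at most $n+1$ evaluations.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}
We now take $p=1$ and let $h$ be the identity, so that $f=F$ is smooth. An algorithm may be randomized, may query any points of $\R^n$, and receives exact answers.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,T_0>0$ with the following property. Let $n\ge10$, and let $L,D,\eps>0$ satisfy $T=LD/\eps^2\ge T_0$. For every algorithm that makes at most $cnT$ value queries, there is a coercive function $f\colon\R^n\to\R$, with $L$-Lipschitz gradient and $f(0)-\inf f\le D$, for which the output $x$ satisfies $\|\nabla f(x)\|>2\eps$ with probability at least $1/2$. The function $f$ is Lipschitz with constant $O(\sqrt{LD})$.

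If each query returns the gradient as well, the same holds with $cT$ in place of $cnT$.
\end{theorem}

The hard function is a tube cut into a background that slopes toward the start of the tube. A tube of depth $\sigma$ with bounded curvature must have width of order $\sqrt\sigma$, so it could ordinarily be followed with long steps. To prevent this, we repeatedly open the tube into a wide chamber with a featureless floor. The path crosses this floor as a shallower and therefore narrower tube, built in the same way. It leaves the chamber through a small exit at a random position.

\subsection{Blocks}
Let $d=n-1\ge9$ and write points as $(\tau,y)\in\R\times\R^d$. Throughout, $\sigma\ge\sigma_*$, where $\sigma_*$ is a sufficiently large absolute constant. No constant depends on $d$. With a scale $\sigma$ we associate three radii,
\[
r=\sigma^{1/2},\qquad w=\sigma^{5/7},\qquad R=\sigma^{5/6}.
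\]
Let $\lambda(u)=3u^2-2u^3$ on $[0,1]$, with $\lambda=0$ for $u\le0$ and $\lambda=1$ for $u\ge1$. Then
\[
\min\{\lambda,1-\lambda\}\le\lambda'\le\tfrac32,\qquad|\lambda''|\le6 .
\]
The bump $\beta(y;c,\rho)\defined\lambda(2-2\|y-c\|/\rho)$ equals $1$ on $\cB(c;\rho/2)$ and vanishes for $\|y-c\|\ge\rho$.

A quantity \emph{glides} from $u_0$ to $u_1$ on $[\tau_0,\tau_0+\Lambda]$ if it equals $u_0+\theta(\tau)(u_1-u_0)$, where $\theta(\tau)=\lambda((\tau-\tau_0)/\Lambda)$. Its derivative vanishes at both ends. If $\|u_1-u_0\|\le2\Lambda/3$, its first and second derivatives are bounded by $1$ and $4/\Lambda$.

\begin{definition}\label{def:block}
A \emph{block of scale $\sigma$} consists of an \emph{exit} $\xi\in\R^d$ with $\|\xi\|\le R/2$ and a $C^1$ function $\Psi$ on $[0,\sigma]\times\R^d$ with the following properties.
\begin{enumerate}[label=\textnormal{(B\arabic*)},leftmargin=32pt]
\item The value and gradient of $\Psi$ agree with those of $(\sigma+20\tau)\beta(y;0,r)$ at $\tau=0$, and with those of $(\sigma+20\tau)\beta(y;\xi,r)$ at $\tau=\sigma$.
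\item We have $0\le\Psi\le\sigma+20\tau$, and $\Psi=0$ whenever $\|y\|\ge R$.
\item The gradient of $\Psi$ is Lipschitz with constant $K_0$.
\item At every point, $\dist\big(\partial_\tau\Psi,\;(-\infty,0]\cup\{20\}\big)\le3\|\nabla_y\Psi\|$.
\end{enumerate}
\end{definition}

Here $K_0$ is an absolute constant, chosen to dominate the absolute Hessian bounds in the next two lemmas. Property (B4) will imply that the gradient of $10\tau-\Psi$ is never small.

\begin{lemma}\label{lem:transport}
On an interval of values of $\tau$, let
\[
\Psi=M\beta(y;c(\tau),\rho_1(\tau))+A(\tau)\beta(y;c(\tau),\rho_2(\tau)),
\]
where $M$ is constant and $A'=20$. Suppose that $c,\rho_1,\rho_2$ are constant or glide, with first derivatives bounded by $1$ and second derivatives bounded by $4/\Lambda$. Suppose also that
\[
1\le\rho_1,\rho_2\le\Lambda,\qquad0\le M\le30\rho_1^2,\qquad10\rho_2\le A\le30\rho_2^2 .
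\]
Then \textnormal{(B3)} and \textnormal{(B4)} hold on this interval.
\end{lemma}
\begin{proof}
Denote the two bumps by $\beta_1$ and $\beta_2$. The bump $\beta_i$ is a fixed $C^{1,1}$ function of $q=\|y-c\|/\rho_i$, and it varies only where $1/2\le q\le1$. There the first and second derivatives of $q$ in $(\tau,y)$ are $O(1/\rho_i)$ and $O(1/\rho_i^2)$, so the same is true of $\beta_i$. The Hessian of $\Psi$ is thus $O(M/\rho_1^2+A/\rho_2^2+1/\rho_2)=O(1)$ almost everywhere. This is (B3).

Both $\nabla_y\beta_i$ are nonnegative multiples of $c-y$, so $\|\nabla_y\Psi\|=M\|\nabla_y\beta_1\|+A\|\nabla_y\beta_2\|$. Moreover, $|\partial_\tau\beta_i|\le(\|c'\|+|\rho_i'|)\|\nabla_y\beta_i\|\le2\|\nabla_y\beta_i\|$. Hence $|\partial_\tau\Psi-20\beta_2|\le2\|\nabla_y\Psi\|$. Finally, $\min\{\lambda,1-\lambda\}\le\lambda'$ gives
\[
\dist(20\beta_2,\{0,20\})\le10\rho_2\|\nabla_y\beta_2\|\le\|\nabla_y\Psi\| .
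\]
Adding the last two bounds proves (B4).
\end{proof}

In particular, for any $\xi$ with $\|\xi\|=R/2$, the function
\begin{equation}\label{eq:base}
\Psi(\tau,y)=(\sigma+20\tau)\,\beta\big(y;\lambda(\tau/\sigma)\xi,r\big)
\end{equation}
is a block of scale $\sigma$ with exit $\xi$. Lemma~\ref{lem:transport} applies to it with $M=0$ and $\Lambda=\sigma$.

\subsection{Nesting blocks}\label{sec:nest}
We build a block of scale $\sigma_+=\sigma^{7/6}$ from blocks of scale $\sigma$. Its radii are $r_+=\sigma^{7/12}$, $w_+=\sigma^{5/6}$, and $R_+=\sigma^{35/36}$. Thus
\[
r\ll r_+\ll w\ll R=w_+\ll R_+\ll\sigma,
\]
where each ratio is a positive power of $\sigma$. Set
\[
\Lambda=2R_+,\qquad N=\Big\lfloor\frac{\sigma_+-\Lambda}{\sigma+4\Lambda}\Big\rfloor .
\]
Take blocks $(\Psi_j,\xi_j)$ of scale $\sigma$ for $j=1,\dots,N$, and centers $c_1,\dots,c_{N+1}\in\cB(0;R_+/2)$. Put $q_0=0$ and $q_j=c_j+\xi_j$.

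Starting at $\tau=0$, lay out $N$ consecutive stages. Stage $j$ has five phases, of lengths $\Lambda,\Lambda,\sigma,\Lambda,\Lambda$. Let $\tau_j$ be the start of its third phase, and split the depth $\sigma_++20\tau$ into
\[
M_j=\sigma_++20\tau_j-\sigma\qquad\text{and}\qquad A_j(\tau)=\sigma+20(\tau-\tau_j).
\]
On the five phases, $\Psi_+$ is defined as follows.
\begin{enumerate}[leftmargin=20pt]
\item \emph{Move.} $\Psi_+=(\sigma_++20\tau)\beta(y;c(\tau),r_+)$, where $c$ glides from $q_{j-1}$ to $c_j$.
\item \emph{Open.} $\Psi_+=M_j\beta(y;c_j,\rho_1(\tau))+A_j\beta(y;c_j,\rho_2(\tau))$, where $\rho_1$ glides from $r_+$ to $4R$ and $\rho_2$ glides from $r_+$ to $r$.
\item \emph{Recurse.} $\Psi_+=M_j\beta(y;c_j,4R)+\Psi_j(\tau-\tau_j,y-c_j)$.
\item \emph{Close.} $\Psi_+=M_j\big[(1-\theta)\beta(y;c_j,4R)+\theta\beta(y;q_j,r_+)\big]+A_j\beta(y;q_j,r)$, where $\theta$ glides from $0$ to $1$.
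\item \emph{Widen.} $\Psi_+=M_j\beta(y;q_j,r_+)+A_j\beta(y;q_j,\rho_2(\tau))$, where $\rho_2$ glides from $r$ to $r_+$.
\end{enumerate}
After stage $N$ comes one more move, from $q_N$ to the exit $\xi_+\defined c_{N+1}$. From then until $\tau=\sigma_+$, we set $\Psi_+=(\sigma_++20\tau)\beta(y;\xi_+,r_+)$.

\begin{lemma}\label{lem:nest}
The pair $(\Psi_+,\xi_+)$ is a block of scale $\sigma_+$, with the same constant $K_0$.
\end{lemma}
\begin{proof}
Values and gradients match at the ends of the phases, because glides start and stop with zero derivative and $\Psi_j$ satisfies (B1). So $\Psi_+$ is $C^1$ and satisfies (B1). Property (B2) follows from $M_j+A_j=\sigma_++20\tau$ and $R_+/2+4R\le R_+$. It now suffices to check (B3) and (B4) on each phase.

Every center and radius that glides changes by at most $R_++R/2\le2\Lambda/3$, and all radii lie between $r$ and $\Lambda$. We have $0\le M_j\le21r_+^2$. In phases 2 through 5,
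\[
10r_+\le\sigma-20\Lambda\le A_j\le21\sigma+40\Lambda\le30r^2 .
\]
Lemma~\ref{lem:transport} therefore covers the moves, phases 2 and 5, and the final interval.

In phase 3, the first term is constant where $\|y-c_j\|<2R$, and there both properties are inherited from $\Psi_j$. Where $\|y-c_j\|>R$, the second term vanishes. There $\partial_\tau\Psi_+=0$ and the Hessian is $O(M_j/R^2)=O(1)$. The curvatures of the two terms never add, so $K_0$ does not grow.

In phase 4, the Hessian is $O\big(M_j(\Lambda^{-2}+\Lambda^{-1}r_+^{-1}+r_+^{-2})+A_jr^{-2}+r^{-1}\big)=O(1)$. Note that $\beta(y;c_j,4R)=1$ on $\cB(q_j;r_+)$. If $\|y-q_j\|\le r$, then locally $\Psi_+=M_j+A_j\beta(y;q_j,r)$, and (B4) follows from Lemma~\ref{lem:transport}. Otherwise
\[
\partial_\tau\Psi_+=M_j\theta'\big[\beta(y;q_j,r_+)-\beta(y;c_j,4R)\big]\le0,
\]
and (B4) holds again.
\end{proof}

\subsection{Finding the exit}
Consider the following game against a random block of scale $\sigma$. A player adaptively names points $(\tau,y)\in[0,\sigma]\times\R^d$. A query is a \emph{hit} if $\|y-\xi\|\le w$. After any other query the player is told $\Psi(\tau,y)$, and in the first-order version also $\nabla\Psi(\tau,y)$. Given an integer $Q$, the \emph{score} $X$ is the smaller of $Q$ and the number of queries before the first hit. Let $Q_0=\lfloor d/8\rfloor$ in the value version and $Q_0=1$ in the first-order version.

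\begin{lemma}\label{lem:game}
There is an absolute constant $c_0>0$ such that, for every $\sigma\ge\sigma_*$, there are a random block of scale $\sigma$ and an integer $Q\ge c_0Q_0\sigma$ for which every player has $\E X\ge2Q/3$.
\end{lemma}
\begin{proof}
By conditioning on the player's random bits, we may assume that the player is deterministic. The target scale can be written as $\sigma_0^{(7/6)^k}$ with $\sigma_0\in[\sigma_*,\sigma_*^{7/6})$. We use induction along the scales $\sigma_0,\sigma_0^{7/6},\dots$, and maintain bounds $\E X\ge\kappa Q$ and $Q\le d\sigma$.

\emph{The first scale.} Use \eqref{eq:base} with $\xi$ uniform on the sphere of radius $R/2$, and let $Q=Q_0$. The value $\Psi(\tau,y)$ depends on $\xi$ only through $y^\trans\xi$. Apply Gram--Schmidt to the $y$-components of the first $Q_0$ queries, adding a new direction whenever one is dependent on its predecessors. This gives orthonormal vectors $u_1,\dots,u_{Q_0}$, where $u_i$ is determined by $u_1^\trans\xi,\dots,u_{i-1}^\trans\xi$. (After a hit, continue the player's strategy arbitrarily. In the first-order version only the first query matters.)

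By rotational invariance, applied one vector at a time, $(u_i^\trans\xi)_{i\le Q_0}$ has the law of the first $Q_0$ coordinates of $\xi$. Hence $\E\sum_i(u_i^\trans\xi)^2=\|\xi\|^2Q_0/d$. A hit forces $\sum_i(u_i^\trans\xi)^2\ge\|\xi\|^2-w^2\ge\|\xi\|^2/2$. By Markov's inequality this has probability at most $2Q_0/d\le1/4$. So we may take $\kappa=3/4$.

\emph{From $\sigma$ to $\sigma_+$.} In Section~\ref{sec:nest}, let the blocks $(\Psi_j,\xi_j)$ be independent copies of the random block of scale $\sigma$. Let the centers $c_j$ be uniform in $\cB(0;R_+/2)$, independent of each other and of the blocks. Put $Q_+=NQ\le d\sigma_+$.

For $1\le j\le N$, let $s_j$ be the time in the move from $q_j$ to $c_{j+1}$ at which the glide parameter $\theta$ equals $\theta_0\defined w/(4R_+)$. Put $s_{N+1}=\sigma_+$. Up to time $s_j$ the center has moved at most $w/3$ from $q_j$. So in phases 4 and 5 of stage $j$, and in the next move up to time $s_j$, all bumps other than $\beta(y;c_j,4R)$ are supported in $\cB(q_j;w)$.

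Fix a player for $\Psi_+$. We run it against a simulator that works in rounds $j=1,\dots,N$. In round $j$, the simulator knows $c_1,\dots,c_j$ and the first $j-1$ blocks, and it plays the game against block $j$. On receiving a query $(\tau,y)$, it submits $(\tau-\tau_j,y-c_j)$ to that game, replacing the first coordinate by $0$ if it lies outside $[0,\sigma]$. If this is a hit, or if $Q$ queries have already been answered in the round, the round ends and the query is carried over, unanswered, to the next round. Otherwise the simulator answers as follows.
\begin{itemize}[leftmargin=20pt]
\item For $\tau\le\tau_j+\sigma$ it gives the true answer, which it can compute from what it knows and the reply of block $j$.
\item In phase 4 of stage $j$ it answers according to $M_j(1-\theta)\beta(y;c_j,4R)$.
\item For all later $\tau$ it answers $0$, with gradient $0$ in the first-order version.
\end{itemize}
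An answered query has $\|y-q_j\|>w$, so the answer is correct whenever $\tau\le s_j$. For $\tau>s_j$ it is correct if $\Psi_+(\tau,y)=0$, since $\Psi_+\ge0$ and (B1) then force the gradient to vanish as well.

Let $X_j$ be the number of queries answered in round $j$. What the simulator knows at the start of the round is independent of block $j$, and $X_j$ is its score against that block. By induction, $\E X_j\ge\kappa Q$.

Call a query answered in round $j$ \emph{bad} if $\|y-\xi_+\|\le w_+$, or if $\tau>s_j$ and $\Psi_+(\tau,y)\ne0$. If no answered query is bad, then the simulation agrees with the real game on all answered queries, and none of them is a hit there. In that case the real score satisfies $X_+\ge\sum_jX_j$.

To bound the probability of a bad query, condition on $c_1,\dots,c_j$ and the first $j$ blocks. This fixes all queries answered in round $j$ and leaves the later centers and blocks with their original law. Fix one such query. The event $\|y-c_{N+1}\|\le w_+$ has probability at most $(2w_+/R_+)^d$. If $\tau>s_j$, choose $i>j$ with $s_{i-1}<\tau\le s_i$. There are two cases.
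\begin{itemize}[leftmargin=20pt]
\item If $\tau$ lies in the move to $c_i$, the center is $(1-\theta)q_{i-1}+\theta c_i$ with $\theta\ge\theta_0$. Given $q_{i-1}$, which is independent of $c_i$, the event $\Psi_+(\tau,y)\ne0$ confines $c_i$ to a ball of radius $r_+/\theta_0$. Its probability is at most $(8r_+/w)^d$.
\item Otherwise $\Psi_+(\tau,\cdot)$ is supported in $\cB(c_i;4R)$, and the probability is at most $(8R/R_+)^d$.
\end{itemize}
Now $r_+/w=\sigma^{-11/84}$ and $w_+/R_+=R/R_+=\sigma^{-5/36}\le\sigma^{-11/84}$. At most $Q_+$ queries are answered, so the probability that one of them is bad is at most
\[
2d\sigma^{7/6}\big(8\sigma^{-11/84}\big)^d\le18\cdot8^9\,\sigma^{-1/84}.
\]
Here we used that the left-hand side decreases in $d\ge9$ when $\sigma_*$ is large. Since $\sum_jX_j\le Q_+$, we conclude that $\E X_+\ge\kappa_+Q_+$ with $\kappa_+=\kappa-18\cdot8^9\sigma^{-1/84}$.

\emph{Accumulating the losses.} The definition of $N$ gives $Q_+/\sigma_+\ge(1-O(\sigma^{-1/36}))\,Q/\sigma$. The scales grow doubly exponentially. So if $\sigma_*$ is large, then over all steps $\kappa$ drops by at most $1/12$, and $Q/\sigma$ drops by at most a factor of $2$. The lemma follows with $c_0=\frac12\sigma_*^{-7/6}$.
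\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take the random block of Lemma~\ref{lem:game}. Let $\gamma$ be a nondecreasing $C^{1,1}$ function with $\gamma(\tau)=\tau$ on $[-2,\sigma]$, with $\gamma'\le1$ and $|\gamma''|\le1$, and with $\gamma'=0$ outside $[-3,\sigma+1]$. Extend $\Psi$ by $(\sigma+20\gamma(\tau))\beta(y;0,r)$ for $\tau<0$ and by $(\sigma+20\gamma(\tau))\beta(y;\xi,r)$ for $\tau>\sigma$. Let $H(u)=u^2/2$ for $|u|\le1$ and $H(u)=|u|-1/2$ otherwise, and define
\[
\varphi(\tau,y)\defined10H(\tau+1)+2H(\|y\|)-\Psi(\tau,y).
\]
This function is coercive, and its gradient is Lipschitz with an absolute constant $K_1$. By (B1) and (B2), $\varphi(0)-\inf\varphi\le20\sigma+25\le21\sigma$. Since $\Psi$ is nonnegative with a Lipschitz gradient, $\|\nabla\Psi\|^2=O(\Psi)=O(\sigma)$, so $\varphi$ is $O(\sqrt\sigma)$-Lipschitz.

We claim that $\|\nabla\varphi(\tau,y)\|<1$ implies $\|y-\xi\|\le r$. Suppose that $\|\nabla\varphi\|<1$, and consider the three ranges of $\tau$.
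\begin{itemize}[leftmargin=20pt]
\item Let $\tau<0$. Both terms of $\nabla_y\varphi$ are nonnegative multiples of $y$, so $2\min\{\|y\|,1\}<1$ and the bump equals $1$. Then $\partial_\tau\varphi=10H'(\tau+1)-20\gamma'(\tau)\le-10$, a contradiction.
\item Let $0\le\tau\le\sigma$. Then $\|\nabla_y\Psi\|<3$, and (B4) gives $\partial_\tau\Psi<9$ or $\partial_\tau\Psi>11$. Thus $|\partial_\tau\varphi|=|10-\partial_\tau\Psi|>1$, a contradiction.
\item Let $\tau>\sigma$. If $\|y-\xi\|>r$, then $\partial_\tau\varphi=10$, a contradiction.
\end{itemize}
This proves the claim.

A query to $\varphi$ with $\|y-\xi\|>w$ can be answered using one query in the game. Indeed, $\Psi$ is known for $\tau<0$, and it vanishes near the query for $\tau>\sigma$. An algorithm for $\varphi$ is therefore a player, and we count its output as one last query. Since $X\le Q$ and $\E X\ge2Q/3$, we have $X\ge Q/3$ with probability at least $1/2$. So an algorithm with at most $Q/3-1$ queries outputs a point with $\|\nabla\varphi\|\ge1$ with probability at least $1/2$. By averaging, this also holds for some fixed block.

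Finally, set
\[
f(x)=\frac{9K_1\eps^2}{L}\,\varphi\Big(\frac{Lx}{3K_1\eps}\Big),\qquad\sigma=\frac{T}{189K_1}.
\]
Then $\nabla f$ is $L$-Lipschitz, $f(0)-\inf f\le D$, and $f$ is $O(\sqrt{LD})$-Lipschitz. Also $\|\nabla f\|=3\eps\|\nabla\varphi\|$ at corresponding points. If $T_0$ is large, then $\sigma\ge\sigma_*$ and $Q/3-1\ge c_0Q_0\sigma/6$. The theorem follows, because $\lfloor d/8\rfloor\ge n/16$.
\end{proof}

\begin{corollary}\label{cor:minimax}
Let $n\ge10$, $T\ge T_0$, and $2^{-2^T}\eps/L\le\delta\le\eps/L$. Over all problems \eqref{eq:problem} that satisfy Assumption~\ref{ass:main} with given $L$ and $D$, the worst-case number of evaluations of $F$ needed to find a $(\delta,\eps)$-stationary point is $\Theta(nLD/\eps^2)$. This holds for both notions in Definition~\ref{def:stat}, for deterministic algorithms, and for randomized algorithms with success probability $2/3$.
\end{corollary}
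\begin{proof}
In this range of $\delta$, the bound of Theorem~\ref{thm:det} is $O(nT)$. Conversely, if $\nabla f$ is $L$-Lipschitz, then $\partial_\delta f(x)\subseteq\cB(\nabla f(x);L\delta)$. Either kind of stationarity then implies $\|\nabla f(x)\|\le2\eps$, and Theorem~\ref{thm:lower} applies.
\end{proof}

\section{Discussion}\label{sec:discussion}
In terms of evaluations of $F$, an arbitrary Lipschitz outer function is no harder than the identity. Algorithm~\ref{alg:ms} attains the optimal order with polynomial work whenever $G\le\sqrt n\,LD/\eps$. This condition holds for all small $\eps$ on any fixed problem, and it holds for the hard instances of Theorem~\ref{thm:lower} when $T$ is large. We do not know whether the term $\sqrt n\,G/\eps$ can be removed while keeping the work polynomial.

The division into two algorithms reflects known obstructions, which already appear when $F$ is the identity and $h$ is accessed through a local oracle. Deterministic methods then need exponentially many queries to reach Goldstein stationarity~\cite{Kornowski,DY}. Getting near an approximately stationary point is exponentially hard even with randomization~\cite{KS22}.

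Our bounds are for the methods of Section~\ref{sec:alg}, and not for the original algorithm of~\cite{LMZ}. We have not optimized the constants or tested the methods numerically. Some restriction on the dimension in Theorem~\ref{thm:lower} is necessary, since the bound fails for $n=1$ and $n=2$~\cite{CBS,HZ}. The value $10$ comes from our choice of exponents, and the dimensions $3\le n\le9$ remain open.

\end{document}
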